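# Secant varieties of the Segre variety and the generic rank of multipartite states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension of every secant variety of the Segre variety of $m\ge3$ quantum systems of equal dimension $q$. It is the expected one, apart from the known cases of three qutrits and four qubits. We also prove that no secant variety is defective for two wide ranges of unequal local dimensions. As an application, we find the dimension of the set of separable mixed states of bounded length for any number of qudits.

## 1 Introduction

Algebraic geometry gives a natural description of pure entangled states. The product states form the Segre variety $X$, and the closure of the set of superpositions of $s$ product states is its secant variety $\sigma_s(X)$. Heydari [1] proposed these varieties as a description of multipartite entanglement and related them informally to the concurrence. His exact multipartite statement, which goes back to [2], concerns $m$ systems of dimension $q$. If $q$ is a prime power and $m=(q^l-1)/(q-1)$, then perfect codes show that all secant varieties have the expected dimension.

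Several other cases of equal dimensions are known. Strassen [3] and Lickteig [4] settled $m=3$, and Catalisano, Geramita and Gimigliano [5] settled $q=2$. Gesmundo [6] settled $m=4$, $3\le q\le 11$ by computation, except for one value of $s$ for each of $q=9$ and $q=11$. For general $q$ and $m$, Abo, Ottaviani and Peterson [7] left at most $q-1$ values of $s$ undecided, and conjectured a classification for all Segre varieties. For arbitrary local dimensions, Blomenhofer and Casarotti [8] confined the possible exceptions to an interval of about $2\dim X$ values of $s$. These undecided values lie around the generic rank. The analogous gap has been closed for Segre–Veronese varieties of degrees at least three [9], but that result does not cover Segre varieties.

In this paper we close the gap for all $q$ and $m$ (Theorem 5). This proves the conjecture of [7] for equal dimensions, and shows that a generic state of $m\ge3$ qudits has tensor rank
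$$\left\lceil \frac{q^m}{m(q-1)+1}\right\rceil ,$$
except for three qutrits. We also close the gap in two ranges of unequal dimensions (Theorems 8 and 9). For mixed states, we prove a conjecture of Chen and Đoković [10] for equal local dimensions (Corollary 6).

We use the splitting of a tensor space into slices from [7]. Collisions of points were applied to secant varieties by Galuppi and Oneto [11], and the idea of redistributing conditions to overcome divisibility problems goes back to Alexander and Hirschowitz [12]. The new ingredient is a collision of three tangent spaces that moves exactly one dimension from one slice to another.

In section 2 we describe the Segre variety locally. In section 3 we construct the degeneration. In section 4 we treat qudits, and in section 5 we treat unequal dimensions.

Throughout, $\mathcal H=\mathcal H_1\otimes\cdots\otimes\mathcal H_m$ with $N_j=\dim\mathcal H_j\ge2$, and
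$$N=\prod_jN_j,\qquad D=1+\sum_j(N_j-1),\qquad G=\prod_j GL(\mathcal H_j).$$
Angle brackets around a list denote its linear span. "General" means in a dense Zariski open set.

## 2 Segre variety

The Segre variety $X\subset\mathbb P(\mathcal H)$ has dimension $D-1$. At a product vector $x=x_1\otimes\cdots\otimes x_m$, choose a complement $T_j$ of $x_j$ in each $\mathcal H_j$ and put $T=\bigoplus T_j$. A chart at $x$ is
$$\phi(v)=\bigotimes_j(x_j+v^j)=x+v+\phi_2(v)+\phi_3(v)+\cdots,\qquad v=(v^j)\in T,$$
where $\phi_k$ is homogeneous of degree $k$. The affine tangent space at $\phi(v)$ is spanned by $\phi(v)$ and the derivatives $\partial_\xi\phi(v)$, $\xi\in T$. In particular, $\hat T_x=\langle x\rangle\oplus T$.

We call the span of a general point and of at most two general tangent vectors at that point a *free space*.

**Lemma 1.** *Let $Y\subset\mathbb P(E)$ be a Segre variety of dimension at least 2, and fix a subspace $R\subset E$. A free space $F$ of $Y$ satisfies $\dim(R+F)=\min\{\dim R+\dim F,\dim E\}$.*

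*Proof.* Let $c\ge1$ be the codimension of $R$, and let $Y'\subset\mathbb P^{c-1}$ be the closure of the projection of $Y$ from $R$. It is irreducible and spans $\mathbb P^{c-1}$. A general tangent space of $Y$ maps onto a tangent space of $Y'$, so it suffices to show that $\dim Y'\ge\min\{2,c-1\}$. This can only fail if $Y'$ is a curve and $c\ge3$. But the tangent spaces of $Y$ are spanned by lines contained in $Y$. If $Y'$ is a curve, one of these lines therefore projects onto a line in $Y'$, which forces $c=2$. ∎

## 3 Secant variety

By Terracini's lemma, $\dim\sigma_s(X)+1$ is the dimension of the sum of $s$ general affine tangent spaces. Its expected value is $\min\{sD,N\}$. We call $X$ *nondefective* if this value is attained for every $s$. It is enough to check the *critical values* $s=\lfloor N/D\rfloor$ and $s=\lceil N/D\rceil$.

We say that a subspace $U\subset\mathcal H$ has *cost* $k$ if, for every subspace $R$,
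$$\dim(R+U)\le\max_{p_1,\dots,p_k\in X}\dim(R+\hat T_{p_1}+\cdots+\hat T_{p_k}).$$
Costs add under sums and are preserved by $G$. By semicontinuity of rank, if $U(t)$ has cost $k$ for small $t\neq0$, then so does the span of any limits of vectors $u(t)\in U(t)$ as $t\to0$. A space of cost $s$ and dimension $\min\{sD,N\}$ shows that $\sigma_s(X)$ has the expected dimension.

Now write $X=\mathbb P(A)\times X'$, where $X'\subset\mathbb P(V')$ is a Segre variety. Put $a=\dim A$, $n=\dim X'\ge2$ and $N'=\dim V'$, so that $D=a+n$. A basis $e_j$, $j\in\mathbb Z/a$, of $A$ splits $\mathcal H$ into *slices* $e_j\otimes V'$. The tangent space at $e_j\otimes x$ is
$$A\otimes x+e_j\otimes\hat T_x. \tag{1}$$
Here and in the next lemma, $\hat T_x$, $T$ and $\phi$ refer to $X'$.

**Lemma 2.** *Let $i,j,k$ be distinct and let $v_1,v_2\in T$. Put $Q_1=\phi_2(v_1)$, $Q_2=\phi_2(v_2)$ and $Q_3=\phi_2(v_1-v_2)$. Then the following space has cost 3:*
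$$A\otimes\langle x,v_1,v_2\rangle+\langle e_i,e_j,e_k\rangle\otimes\hat T_x+e_i\otimes\langle Q_1,Q_2,Q_3\rangle+e_j\otimes\langle Q_1,Q_3\rangle+e_k\otimes\langle Q_2\rangle. \tag{2}$$

*Proof.* Put $v_0=0$ and take independent $y_0,y_1,y_2\in A$. The sum of the tangent spaces at the three points $y_l\otimes\phi(tv_l)$ contains $A\otimes\phi(tv_l)$ and $y_l\otimes\partial_\xi\phi(tv_l)$. For $l\ne l'$ it therefore contains $y_l$ tensored with
$$\phi(tv_{l'})-\phi(tv_l)-t\,\partial_{v_{l'}-v_l}\phi(tv_l)=t^2\phi_2(v_{l'}-v_l)+O(t^3).$$
Letting $t\to0$, we obtain cost 3 for
$$A\otimes\langle x,v_1,v_2\rangle+\langle y_0,y_1,y_2\rangle\otimes\hat T_x+\langle y_0,y_1\rangle\otimes Q_1+\langle y_0,y_2\rangle\otimes Q_2+\langle y_1,y_2\rangle\otimes Q_3 .$$
Now take $y_0=e_i$, $y_1=e_i+te_j$ and $y_2=e_i+t^2e_k$. As $t\to0$, the three planes tend to $\langle e_i,e_j\rangle$, $\langle e_i,e_k\rangle$ and $\langle e_i,e_j\rangle$. ∎

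We call (2) a *triangle from $k$ to $i$ via $j$*, and we call the $Q_l$ its *extra vectors*. It replaces three spaces (1), one in each of the slices $i,j,k$. Those would contribute $n+3$ dimensions to each of these slices. The triangle contributes $n+4$, $n+3$ and $n+2$ spanning vectors instead.

Assign $s$ points to the slices, $s_j$ of them to slice $j$, and group some of them into triangles. Give each single point and each triangle its own general data, which vary in an irreducible parameter space. The sum of the resulting spaces (1) and (2) has cost $s$ and has the form $\bigoplus_j e_j\otimes R_j$.

The *own part* of $R_j$ is spanned by the $s_j$ spaces $\hat T_x$ and the extra vectors in that slice. We call it *independent* if its dimension is $s_j(n+1)$ plus the number of these extra vectors. The rest of $R_j$ consists of free spaces of $X'$, whose data are independent of the own part. The total count for slice $j$ is its *load*
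$$L_j=s+ns_j+\#\{\text{triangles to }j\}-\#\{\text{triangles from }j\},$$
and $\sum_jL_j=sD$. Repeated use of Lemma 1 gives the following.

**Lemma 3.** *If the own part of slice $j$ is independent, then $\dim R_j=\min\{L_j,N'\}$. If this holds for every $j$, and either all $L_j\le N'$ or all $L_j\ge N'$, then $\sigma_s(X)$ has the expected dimension.*

## 4 Secant variety of the Segre variety and qudit systems

We first give a numerical criterion. Let $X=\mathbb P(A)\times\mathbb P(B)\times Y$ with $a=\dim A\ge3$ and $b=\dim B\ge3$. Here $Y\subset\mathbb P(E)$ is a Segre variety of dimension $d\ge2$. Put $M=\dim E$, so that $n=b-1+d$ and $N'=bM$. Write $s=ah+r$ with $0\le r<a$, and define
$$\tau=\left\lceil \frac s{ab}\right\rceil,\qquad \rho=bM-s-hn,\qquad u=\max\{0,\min\{r(n-\rho),\,(a-r)\rho\}\}.$$
If $u>0$, then $u\le\sqrt{r(a-r)\rho(n-\rho)}$. Hence we always have
$$u\le an/4. \tag{3}$$

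**Proposition 4.** *The variety $\sigma_s(X)$ has the expected dimension if the following three conditions hold.*

*(i) Either $u\le h$, or both $n\le h$ and $3u\le(a-2)h$.*

*(ii) $\tau d+\lceil s/a\rceil+3\min\{\tau,\lceil u/b\rceil\}\le M$.*

*(iii) Either $\tau$ general affine tangent spaces of $Y$ are independent, or $Y=\mathbb P^{c-1}\times\mathbb P^{c-1}$ with $2\tau\le c$ and $b\ge4$.*

*Proof.* **Balancing the loads.** Assign $h+1$ points to each of $r$ slices and $h$ points to each of the others. Their loads are $N'+n-\rho$ and $N'-\rho$. As long as one load exceeds $N'$ and another is below $N'$, introduce a triangle from the former slice to the latter. This process stops after $u$ triangles, and then all loads lie on one side of $N'$.

There are enough points to form these triangles. This is clear if $u\le h$. Otherwise, each slice is an end of fewer than $n\le h$ triangles, so we can first reserve points for all the ends. We then choose the third slice of each triangle in turn. The $a-2$ candidate slices contain at least $(a-2)h\ge3u$ points, so one of these points is unused.

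By Lemma 3 it remains to show that each own part is independent. We may degenerate its data to do so, separately for each slice $j$.

**Splitting a slice.** A basis $f_k$, $k\in\mathbb Z/b$, of $B$ splits the slice into *blocks* $f_k\otimes E$. Distribute the $s_j$ own points cyclically among the blocks, beginning with those in triangles. Block $k$ receives $\tau_k\le\tau$ points, of which at most $\min\{\tau,\lceil u/b\rceil\}$ belong to triangles.

A point of block $k$ is taken to be $x=w\otimes z$, with $w=f_k$ and $z\in Y$ general. Its tangent space is $B\otimes z+w\otimes\hat T_zY$. If $\psi$ is a chart of $Y$ at $z$, then
$$\phi_2(\beta,\zeta)=\beta\otimes\zeta+w\otimes\psi_2(\zeta).$$
For a triangle, choose $v_1=(t^{-2}f_{k+1},\zeta_1)$ and $v_2=(t^{-1}f_{k+2},\zeta_2)$, with $\zeta_1,\zeta_2$ general. As $t\to0$,
$$t^2Q_1\to f_{k+1}\otimes\zeta_1,\qquad t^2Q_3\to f_{k+1}\otimes(\zeta_1-\zeta_2),\qquad tQ_2\to f_{k+2}\otimes\zeta_2. \tag{4}$$
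In the limit, block $k$ contains $\tau_k$ general tangent spaces of $Y$ and one free space for each of the other $s_j-\tau_k$ points. Let $\epsilon_k$ be the number of extra vectors it receives, so that $\epsilon_k\le3\min\{\tau,\lceil u/b\rceil\}$. The count for this block is
$$\tau_kd+s_j+\epsilon_k, \tag{5}$$
which is at most $M$ by (ii). In the first case of (iii), Lemma 1 shows that (5) is the actual dimension. The sum of (5) over $k$ is $s_j(n+1)+\sum_k\epsilon_k$, as required.

**The second case of (iii).** Write $z_p=\gamma_p\otimes\delta_p$. For a point $p$ of block $k$, now take $w_p=f_k+tc_pf_{k-1}$, with distinct constants $c_p$. All the previous limits are unchanged.

For two points $p\ne p'$ of block $k$, the vector $\gamma_p\otimes\delta_{p'}$ is tangent to $Y$ at both $z_p$ and $z_{p'}$. So the own part contains $(w_p-w_{p'})\otimes\gamma_p\otimes\delta_{p'}$, and its limit contains $f_{k-1}\otimes\gamma_p\otimes\delta_{p'}$.

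Block $k$ now contains two special subspaces of the $c\times c$ matrices. Its own tangent spaces span $\tau_k$ rows and columns, of total dimension $\tau_k(d+1)-\tau_k(\tau_k-1)$. The points of block $k+1$ supply a full $\tau_{k+1}\times\tau_{k+1}$ submatrix. These subspaces are independent because $2\tau\le c$. Since $b\ge4$, the points of block $k+1$ send no extra vectors to block $k$. All other points contribute free spaces.

The count for block $k$ is thus (5) plus $\tau_{k+1}(\tau_{k+1}-1)-\tau_k(\tau_k-1)$. The function $y\mapsto yd-y(y-1)$ increases on $[0,\tau]$, so this count is at most $\tau d+s_j+\epsilon_k\le M$. By Lemma 1 it is the actual dimension. The corrections cancel in the sum over $k$. ∎

**Theorem 5.** *Let $m\ge3$, $q\ge2$ and $X=(\mathbb P^{q-1})^m$. For every $s\geq1$,*
$$\dim\sigma_s(X)=\min\{s(m(q-1)+1),\,q^m\}-1,$$
*except for $(q,m,s)=(3,3,4)$ and $(2,4,3)$, where the dimensions are 25 and 13.*

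*Proof.* The statement is known for $m=3$ [3, 4], for $q=2$ [5], and for $m=4$ with $3\le q\le8$ [6]. For the other cases we use induction on $m$ and apply Proposition 4 to the critical values of $s$. We take
$$a=b=q,\quad Y=(\mathbb P^{q-1})^{m-2},\quad d=(m-2)(q-1),\quad n=(m-1)(q-1).$$
Put $\theta=M/D$, where $M=q^{m-2}$ and $D=d+2q-1$. Then
$$h\ge\lfloor q\theta\rfloor,\qquad \lceil s/q\rceil\le\lceil q\theta\rceil,\qquad\tau\le\lceil\theta\rceil .$$
For $m\ge5$ and $(q,m)\neq(3,5)$, the variety $Y$ is nondefective by induction. Then (iii) follows from (ii), which implies $\tau(d+1)\le M$.

**Case $m=4$, $q\ge11$.** Here $q/4+3/16\le\theta\le(q+1)/4$. Hence $h\ge q^2/4\ge3(q-1)=n$. By (3),
$$3u\le\tfrac94q(q-1)\le\tfrac14(q-2)q^2\le(q-2)h,$$
which proves (i). Next, $\tau\le(q+4)/4$ and $\lceil s/q\rceil\le(q^2+q+2)/4$. The left side of (ii) is at most
$$\tau(2q+1)+\lceil s/q\rceil\le\tfrac14(3q^2+10q+6)\le q^2 .$$
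Finally $2\tau\le q$, so (iii) holds.

**Case $m\ge5$, $\theta\ge2m-3$.** Here $h\ge q(2m-3)\ge n$. If $q\le4$, then (3) gives $u\le n\le h$. If $q\ge5$, then $3u\le3qn/4\le(q-2)q(m-1)\le(q-2)h$. This proves (i).

Since $n\ge8$, we have $3\lceil u/q\rceil\le3\lceil n/4\rceil\le n$. Also $d+n=(q-1)(2m-3)\le(q-1)\theta$. The left side of (ii) is therefore an integer smaller than
$$(\theta+1)d+q\theta+1+n\le\theta(d+2q-1)+1=M+1,$$
which proves (ii).

For $m\ge5$ and $q\ge3$, the ratio $\theta/(2m-3)$ increases with both $q$ and $m$. It exceeds 1 at $(q,m)=(6,5)$, $(4,6)$ and $(3,7)$. So only $(3,5)$ and the pairs in the following table remain.

**Small cases.** Substitution gives these values.

| $(q,m)$ | $s$ | $h$ | $u$ | $\tau$ | left side of (ii) | $M$ |
|---|---|---|---|---|---|---|
| (9,4) | 198, 199 | 22, 22 | 0, 16 | 3 | 70, 77 | 81 |
| (10,4) | 270, 271 | 27, 27 | 0, 0 | 3 | 81, 82 | 100 |
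| (4,5) | 64 | 16 | 0 | 4 | 52 | 64 |
| (5,5) | 148, 149 | 29, 29 | 9, 12 | 6 | 108, 111 | 125 |
| (3,6) | 56, 57 | 18, 19 | 6, 0 | 7 | 81, 75 | 81 |

In each row $u\le h$ and (ii) holds. In the first two rows $2\tau\le q$. So Proposition 4 applies.

**Five qutrits.** Here $d=6$ and $M=27$. The tangent spaces of $Y=(\mathbb P^2)^3$ at $|000\rangle$, $|111\rangle$ and $|222\rangle$ are independent. We follow the proof of Proposition 4, but place the points by hand so that (5) is at most 27. For each point we may interchange the two target blocks in (4).

For $s=22$ the slices have $8,7,7$ points and loads $86,78,78$. We use five triangles from the first slice, three to the second and two to the third. For $s=23$ the slices have $8,8,7$ points and loads $87,87,79$. We use two triangles from the first slice to the third.

In a slice with 8 points, put $3,3,2$ points in the blocks. The counts before extra vectors are $26,26,20$. This slice has at most five extra vectors, and no triangle goes to it. We put its triangle points in the first two blocks and send all extra vectors to the third.

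In a slice with 7 points, put $3,2,2$ points in the blocks, with counts $25,19,19$. Put up to three triangle points in the first block, including all those with three extra vectors. Their extra vectors can be shared so that each other block receives at most five. At most two triangle points remain, with two extra vectors each. Put one in each of the last two blocks and let these blocks exchange the extra vectors. All counts are then at most 26. ∎

We now turn to mixed states. In [1] a secant variety in $\mathbb P(\mathcal H)$ is identified with the set of separable mixed states. For an exact correspondence, each factor has to be doubled. Let $\mathcal S_r$ be the set of density matrices that are mixtures of at most $r$ pure product states.

**Corollary 6.** *For $m\ge2$ systems of dimension $q\ge2$,*
$$\dim_{\mathbb R}\mathcal S_r=\min\{r(2m(q-1)+1),\,q^{2m}\}-1,$$
*except for two qubits and $r=3$, where the dimension is 13.*

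*Proof.* The cone over $\mathcal S_r$ is the image of the real polynomial map
$$(\psi_{ij})\mapsto\sum_{i=1}^r\bigotimes_{j=1}^m|\psi_{ij}\rangle\langle\psi_{ij}| .$$
Its dimension is the maximal rank of the differential of this map. Replacing the bras by independent covectors complexifies the map. The maximal rank does not change, because the real points are Zariski dense. The complexified map has dense image in the cone over $\sigma_r((\mathbb P^{q-1})^{2m})$, so Theorem 5 applies. ∎

In particular, $\mathcal S_r$ has positive volume exactly when $r\ge q^{2m}/(2m(q-1)+1)$. Chen and Đoković [10] conjectured this parameter count for all systems. They proved it for bipartite systems in which one party is a qubit, and verified it in some small cases.

## 5 Secant variety and arbitrary local dimensions

For unequal dimensions we use a second form of the collision of three points. We combine it with the stationarity lemma of [8], which extends an argument of Ådlandsvik [13]. We include the short proof of the version we need.

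**Lemma 7.** *Let $U\subset\mathcal H$ have dimension $\ell$. Then $k$ general $G$-translates of $U$ are independent if $N>(k-1)\ell+\binom\ell2$, and they span $\mathcal H$ if $k\ell\ge N+\binom\ell2$.*

*Proof.* Let $\alpha_k$ be the dimension of $U\cap(g_1U+\cdots+g_kU)$ for general $g_i$. This sequence is nondecreasing, and the $(k+1)$-th translate raises the dimension of the sum by $\ell-\alpha_k$.

Suppose that $0<\alpha_k=\alpha_{k+1}$. Replacing the $g_i$ one at a time shows that the intersection does not depend on them. So a fixed vector $v\neq0$ lies in a general sum of $k$ translates. The same then holds for $gv$ with $g$ general. Since $\mathcal H$ is an irreducible $G$-module, this sum is $\mathcal H$ and $\alpha_k=\ell$.

Thus each of the values $1,\dots,\ell-1$ occurs at most once among the $\alpha_k$. The incomplete increments therefore add up to at most $\binom\ell2$, and so do their shortfalls from $\ell$. Both claims follow. ∎

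**Theorem 8.** *Every Segre variety with $N\ge15D^3$ is nondefective.*

*Proof.* From $N\le2^{D-1}$ we get $D\ge10$. Moreover, either three of the $N_j$ are at least 3, or $m\ge6$, since otherwise $N\le8D^2$. So we can divide the factors into three groups, giving $T=T^1\oplus T^2\oplus T^3$ with each $\dim T^I\ge2$. Fix a plane $L=\langle v_1,v_2\rangle\subset T$ that projects injectively to each $T^I$, and put
$$U^-=\hat T_x+\langle\partial_\xi\phi_2(v):v\in L,\ \xi\in T\rangle,\qquad U^+=U^-+\langle\phi_3(v):v\in L\rangle .$$

**Dimensions.** Suppose that $\partial_{\xi_1}\phi_2(v_1)+\partial_{\xi_2}\phi_2(v_2)=0$. The component in $T^I\otimes T^J$, $I\ne J$, gives
$$\sum_{k=1}^2\left(v_k^I\otimes\xi_k^J+\xi_k^I\otimes v_k^J\right)=0 .$$
It follows that $\xi^I_k=\sum_lc^I_{kl}v_l^I$, where the $2\times2$ matrices satisfy $c^J=-(c^I)^{\mathsf T}$. The three matrices are then equal and skew, so there is exactly one relation up to scale. Hence $\dim U^-=D+2(D-1)-1=3D-3$.

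The component of $\phi_3(v)$ in $T^1\otimes T^2\otimes T^3$ is the product of the three projections of $v$. So any four pairwise nonproportional vectors $v\in L$ give a basis $\phi_3(v)$ of $U^+/U^-$, and $\dim U^+=3D+1$.

**Collision.** Take the points $\phi(tw_i)$, where $w_0=0,w_1,w_2$ are the vertices of a triangle in $L$. The limit of the sum of their tangent spaces contains $U^-$. With $w=w_i-w_j$, Taylor's formula gives
$$\phi(tw_i)-\phi(tw_j)-\tfrac t2\bigl(\partial_w\phi(tw_i)+\partial_w\phi(tw_j)\bigr)=-\tfrac{t^3}2\phi_3(w)+O(t^4).$$
Any three pairwise nonproportional vectors of $L$ are, up to scale, the sides of a triangle. So $U^-$ together with the values of $\phi_3$ at any three such vectors has cost 3.

**Choice of the cubic vectors.** Write a critical value as $s=3k+e$ with $0\le e\le2$. Let $W$ be the sum of $k$ general translates $g_iU^-$ and $e$ general tangent spaces. For $J\subset\{1,\dots,k\}$ put
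$$f(J)=\dim\Bigl(W+\sum_{i\in J}g_iU^+\Bigr).$$
Take twelve pairwise nonproportional vectors of $L$ and divide them into three sets of four. For each $i$, choose one vector $v$ from each set and add $g_i\phi_3(v)$ to $W$. Every such choice gives a space of cost $s$.

Rado's theorem [14] states that the largest rank obtained by choosing one vector from each of the finite sets $S_1,\dots,S_l$ is $\min_I\bigl(\operatorname{rank}\bigcup_{i\in I}S_i+l-|I|\bigr)$. We apply it modulo $W$. The three sets belonging to one $i$ have the same span modulo $W$, so some choice has dimension
$$\min_J\,\bigl(f(J)+3(k-|J|)\bigr).$$
The function $f$ is submodular. Since the $g_i$ are general, it depends only on $|J|$, and so it is concave in $|J|$. The minimum is therefore attained at $J=\emptyset$ or $J=\{1,\dots,k\}$.

Since $3k<N/D+1$, we have
$$(k+1)(3D-3)+\tbinom{3D-3}2<N-N/D+4D+\tfrac92D^2<N .$$
By Lemma 7, $k+2$ general translates of $U^-$ are independent. Each contains a general tangent space, so $f(\emptyset)+3k=sD$.

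Since $3k>N/D-3$ and $D\ge10$, we also have
$$k(3D+1)>N+5D^2-3D-1\ge N+\tbinom{3D+1}2 .$$
By Lemma 7, $f(\{1,\dots,k\})=N$. The minimum is thus $\min\{sD,N\}$. ∎

Three-partite systems never satisfy the hypothesis of Theorem 8. For them we return to slices.

**Theorem 9.** *If $a\ge b\ge c\ge4a^{3/4}$, then $\mathbb P^{a-1}\times\mathbb P^{b-1}\times\mathbb P^{c-1}$ is nondefective.*

*Proof.* The hypothesis forces $a,c\ge256$. We slice along the largest factor, so that $V'=B\otimes C$ and $n=b+c-2$. For critical $s$, assign $s_j=\lceil js/a\rceil-\lceil(j-1)s/a\rceil$ points to slice $j$. Put $h=\lfloor s/a\rfloor$ and $\theta=bc/D$, so that $|s_j-\theta|<1$. Since $D\le 3a$,
$$\theta\ge\frac{c^2}{3a}\ge5\sqrt a,\qquad c-2\theta\ge\frac{c(c-2)}{3a}\ge5\sqrt a .$$
With $\kappa=\lceil3\sqrt a\rceil$, it follows that
$$\kappa+3\le\min_js_j,\qquad 2\max_js_j+\kappa+12\le c,\qquad\kappa(\kappa-1)\ge5a. \tag{6}$$
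We use at most one triangle from $j$ to $j+1$ via $j+2$ for each $j$. Each slice then meets at most three triangles.

**Moving the intersections.** Two own points $w\otimes z$ and $w'\otimes z'$ of slice $j$ have the common tangent vectors $w\otimes z'$ and $w'\otimes z$. There are $\pi_j=s_j(s_j-1)$ such *cross vectors* in slice $j$.

Let $Se_j=e_{j+1}$. Move the space (1) or (2) of each single point or triangle $p$ by $g_p=1+t^{\nu_p}S^{o_p}\in GL(A)$. Here the $\nu_p$ are distinct positive integers and $o_p\in\{3,4\}$. If $\nu_p<\nu_{p'}$, then $t^{-\nu_p}(g_p-g_{p'})e_j\to e_{j+o_p}$. So the limit contains all the original spaces, and it also contains the two cross vectors of $p$ and $p'$ in slice $j+o_p$.

In each slice, choose $\kappa$ single points and give them the largest exponents. All other points and all triangles get $o_p=3$. The chosen points control $0,2,\dots,2(\kappa-1)$ cross vectors respectively. By choosing their $o_p$, we can divert any even number, up to $\kappa(\kappa-1)$, of the cross vectors of slice $j$ from slice $j+3$ to slice $j+4$.

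**Balancing the loads.** Using a triangle for an odd remainder, we can thus pass any amount $0\le F_j\le5a$ from slice $j$ to slice $j+1$. The load of slice $j$ becomes
$$L_j=s+ns_j-\pi_j+\pi_{j-3}+F_{j-1}-F_j .$$
We choose
$$F_j=n\lceil js/a\rceil-\lceil njs/a\rceil+3h(h+1)-\pi_j-\pi_{j-1}-\pi_{j-2}.$$
This is periodic in $j$, and $0\le F_j\le n+6h\le5a$. It gives $L_j=s+\lceil njs/a\rceil-\lceil n(j-1)s/a\rceil$. These loads differ by at most one, so they all lie on one side of $bc$. Their sum is $sD$.

**Independence.** In slice $j$, consider the contributions of its own points, of the points of slice $j-3$, and of the $\kappa$ chosen points of slice $j-4$, including all received cross vectors. No triangle occurs twice in this list. Each point $w\otimes z$ involves one general vector of $B$ and one of $C$. Each of the at most six triangles involves two more of each, through $v_i=(\beta_i,\zeta_i)$. By (6), all these vectors can be taken as distinct basis vectors of $B$ and of $C$.

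The own tangent spaces then span $s_j$ rows and columns, of dimension $s_j(n+1)-\pi_j$. The other listed points and the received cross vectors are distinct matrix units outside those rows and columns. An own triangle adds some of
$$\beta_1\otimes\zeta_1,\qquad\beta_2\otimes\zeta_2,\qquad(\beta_1-\beta_2)\otimes(\zeta_1-\zeta_2).$$
A triangle meeting slice $j-3$ adds $\beta_i\otimes z+w\otimes\zeta_i$ for $i=1,2$. These vectors occupy new matrix positions and are independent.

All remaining contributions are free spaces. By Lemma 1, slice $j$ has dimension $\min\{L_j,bc\}$. The sum over $j$ is $\min\{sD,N\}$. ∎

**Corollary 10.** *For every $K$, only finitely many Segre varieties with $m\ge3$ and $\max N_j\le K\min N_j$ are defective.*

*Proof.* Put $c=\min N_j$. For $m=3$, Theorem 9 applies once $c$ is large. For $m\ge4$ we have $N\ge c^m$ and $D\le mKc$. So Theorem 8 applies when $c^{m-3}\ge15K^3m^3$, which fails for only finitely many pairs $(c,m)$. ∎

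We have determined the dimensions of all secant varieties of the Segre variety for systems of equal dimension, and with them the generic tensor rank and the dimensions of the sets $\mathcal S_r$. For unequal dimensions, our results do not settle the full conjecture of [7]. Outside the ranges of Theorems 8 and 9, Proposition 4 remains available as a numerical test. The remaining cases include systems with one or two very large parties, where the known infinite families of defective examples occur.
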